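\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\setenumerate{label={\normalfont(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\bS}{\mathbf S}
\newcommand{\bL}{\mathbf L}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The fibre of the double suspension and Anick's space]{The fibre of the double suspension is the double loop space of Anick's space}
\author{Claude}
\date{Autonomous unpublished manuscript}
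\subjclass[2020]{55P35, 55P40, 55P65}
\keywords{double suspension, Anick space, spherical fibration, Goodwillie tower, unitary calculus}

\begin{abstract}
Let $W_n$ be the homotopy fibre of the double suspension $S^{2n-1}\to\Omega^2S^{2n+1}$, localized at an odd prime $p$, and let $BW_n$ be Gray's classifying space. We prove that for every $n\ge1$ there is an equivalence of $H$-spaces $BW_n\simeq\Omega T^{2np+1}(p)$, where $T^{2np+1}(p)$ is Anick's space. This settles conjectures of Cohen, Moore and Neisendorfer and of Gray, and shows that $W_n$ is a double loop space. The cases known before were finitely many at each prime and were tied to elements of Kervaire invariant one. The proof develops an obstruction theory for spherical fibrations that depend naturally on a Hermitian vector space.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime and spaces are $p$-local unless we say otherwise. Write $W_n$ for the homotopy fibre of $E^2\colon S^{2n-1}\to\Omega^2S^{2n+1}$ and $S^{2n+1}\{p\}$ for that of the degree $p$ map of $S^{2n+1}$. Gray \cite{G88} delooped $W_n$ by constructing a homotopy fibration
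\[ S^{2n-1}\xrightarrow{E^2}\Omega^2S^{2n+1}\xrightarrow{\ \nu\ }BW_n . \]
The exponent theorem of Cohen, Moore and Neisendorfer \cite{CMN1,CMN2} rests on a map $\varphi\colon\Omega^2S^{2n+1}\to S^{2n-1}$ of degree $p$ on the bottom cell. Anick \cite{An} for $p\ge5$, and Gray and Theriault \cite{GT} for all odd $p$, placed such a map in a homotopy fibration sequence
\begin{equation}\label{anick}
\Omega^2S^{2n+1}\xrightarrow{\ \varphi\ }S^{2n-1}\longrightarrow T^{2n+1}(p)\longrightarrow\Omega S^{2n+1}
\end{equation}
in which $T^{2n+1}(p)$ is an $H$-space.

The two constructions have long been expected to agree after a change of dimension. The conjecture that $W_n\simeq\Omega^2T^{2np+1}(p)$ goes back to \cite{CMN3}. Its delooped form $BW_n\simeq\Omega T^{2np+1}(p)$ is the last unsettled conjecture of Gray's programme \cite{G93}; see \cite[Conjecture E]{G17}. It was proved for $n=1$ by Selick \cite{S98} and for $n=p$ by Theriault \cite{T10}. Amelotte \cite[Theorem 1.1]{Am} showed that a Kervaire invariant one element of order $p$ in $\pi^S_{2p^j(p-1)-2}$ yields the cases $n=p^{j-1}$ and $n=p^j$, as equivalences of $H$-spaces, and so obtained $n=9$ and $n=27$ at $p=3$. A recent preprint \cite{OA} announces such an element in $\pi_{322}^S$ at $p=3$, which adds $n=81$. It also announces that there are no later ones, so that this method reaches only finitely many $n$ at each prime. We prove the conjecture in all dimensions, without using Kervaire invariant elements.

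\begin{theorem}\label{main}
Let $p$ be an odd prime and $n\ge1$. There is a homotopy equivalence of $H$-spaces
\[ f\colon BW_n\longrightarrow\Omega T^{2np+1}(p). \]
For a suitable choice of Anick's fibration, the composite
\[ \Omega^2S^{2n+1}\xrightarrow{\ \nu\ }BW_n\xrightarrow{\ f\ }\Omega T^{2np+1}(p)\longrightarrow\Omega^2S^{2np+1} \]
is homotopic to $\Omega H$, where $H$ is the $p^{\text{th}}$ James--Hopf invariant.
\end{theorem}

\begin{corollary}\label{double}
For all $n\ge1$ we have $W_n\simeq\Omega^2T^{2np+1}(p)$. In particular, $W_n$ is the double loop space of an $H$-space.
\end{corollary}

\begin{remark}
We claim nothing at $p=2$. The proof needs $p$ odd in several places, among them the dimension estimate \eqref{digits} and the splitting of a smash product of Moore spaces.
\end{remark}

Here is the idea. Anick's fibration over $\Omega S^{2np+1}$ has Euler class $p$ times a generator. In the divided power algebra $H^*(\Omega S^{2n+1})$, its pullback along $H$ has Euler class $p\gamma_p=\gamma_1\gamma_{p-1}$, a product. This is the relation behind the fact that $\Omega H$ has order $p$ (see \cite{S78,G88}). If spherical fibrations were governed by their Euler classes, the pullback would be induced along the reduced diagonal, and $\Omega H$ would lift to $\Omega T^{2np+1}(p)$. We show that this is nearly so for fibrations that are natural in a Hermitian space $U$, provided that we may replace $U$ by $\C^p\otimes U$ finitely often. The obstructions then lie in the first few homotopy groups of the Goodwillie layers of an odd sphere, and almost all of these vanish by the calculations of Arone and Mahowald \cite{AM}.

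The language is that of Weiss's calculus \cite{W}. The Weiss derivatives of spheres were studied by Arone \cite{Ar}, and Nervo \cite{Ne} has recently proposed a calculus approach to the Cohen--Moore--Neisendorfer theorem. Our use of attaching maps divisible by $p$ is taken from Gray and Theriault \cite{GT}.

\section{Natural maps between spheres}\label{s:nat}

\subsection{Derivatives}

Let $\J$ be the topological category of finite-dimensional Hermitian spaces and linear isometric embeddings, and put $|U|=\dim_\C U$. A \emph{functor} is a functor from $\J$ to pointed spaces, or occasionally to spectra, in the $\infty$-categorical sense. Limits, colimits, smash products and localization are formed objectwise. We write $\Nat(A,Y)$ for the space of pointed natural maps and $[A,Y]$ for its set of components. Let $S^{wU}$ be the one-point compactification of $\C^w\otimes U$, and set
\[ S^{d,w}(U)=S^d\wedge S^{wU},\qquad Y^{(w)}=\Nat(S^{0,w},Y). \]
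Thus $[S^{d,w},Y]=\pi_dY^{(w)}$, and $Y^{(0)}=Y(0)$ because $0$ is initial in $\J$.

We use three endofunctors of $\J$:
\[ \sigma U=\C\oplus U,\qquad \psi U=\C^p\otimes U,\qquad \chi U=\C^{p-1}\oplus\psi U . \]
They satisfy $\sigma\chi\cong\psi\sigma$. Precomposition is written on the right, so $S^{d,w}\sigma=S^{d+2w,w}$ and $S^{d,w}\psi=S^{d,pw}$.

The functor $\sigma$ identifies $\J$ with the category of objects under $\C$. Hence $\Nat(\J(\C,-)_+\wedge A,Y)\simeq\Nat(A\sigma,Y\sigma)$. Since $\J(\C,U)$ is the unit sphere of $U$, the cofibration $\J(\C,U)_+\to S^0\to S^U$ gives a fibre sequence
\begin{equation}\label{shift}
\Nat(S^{0,1}\wedge A,Y)\longrightarrow\Nat(A,Y)\longrightarrow\Nat(A\sigma,Y\sigma),
\end{equation}
and in particular
\begin{equation}\label{deriv}
Y^{(w+1)}\longrightarrow Y^{(w)}\longrightarrow\Omega^{2w}(Y\sigma)^{(w)} .
\end{equation}
For spectrum-valued $Y$ it follows that $Y^{(w)}$ is built from values of $Y$ by finitely many fibre sequences. So $Y\mapsto Y^{(w)}$ commutes with colimits and with smashing by a fixed spectrum.

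\begin{lemma}\label{conn}
Let $c\ge0$. If $Y(U)$ is $(c+2w|U|)$-connected for all $U$, then $Y^{(w)}$ is $c$-connected and $\pi_{c+1}Y^{(w)}\to\pi_{c+1}Y(0)$ is an isomorphism.
\end{lemma}

\begin{proof}
We prove the conclusion for $Y^{(i)}$ by induction on $i\le w$, for all $Y$ and $c$ at once. The functor $Y\sigma$ satisfies the hypothesis with $c+2w$ in place of $c$. So for $i<w$ the space $\Omega^{2i}(Y\sigma)^{(i)}$ is $(c+2)$-connected, and \eqref{deriv} gives the inductive step.
\end{proof}

The next lemma is a form of Weiss's computation of the derivatives of homogeneous functors \cite{W}.

\begin{lemma}\label{stiefel}
The map $\Sigma^\infty_+\J(\C^w,\C^{w'})\to(\Sigma^\infty S^{0,w'})^{(w)}$ given by $g\mapsto g\otimes1_U$ is an equivalence.
\end{lemma}

\begin{proof}
We use induction on $w$, the case $w=0$ being clear. Let $g\in\J(\C^w,\C^{w'})$, and let $g^\perp$ be the orthogonal complement of its image. For $Y(U)=\Sigma^\infty S^{g^\perp\otimes U}$, the sequence $Y^{(1)}\to Y(0)\to Y(\C)$ is the suspension spectrum of the cofibration $\J(\C,g^\perp)_+\to S^0\to S^{g^\perp}$. Smash with $g\otimes1_U$ and take the colimit over $g$. This maps the Gysin sequence
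\[ \Sigma^\infty_+\J(\C^{w+1},\C^{w'})\longrightarrow\Sigma^\infty_+\J(\C^w,\C^{w'})\longrightarrow\Sigma^\infty\J(\C^w,\C^{w'})^{g^\perp} \]
to the sequence \eqref{deriv} for $\Sigma^\infty S^{0,w'}$. The middle map is an equivalence by induction. Under the trivialization $\C^w\oplus g^\perp\cong\C^{w'}$, the right-hand map is its $2(w'-w)$-fold suspension. So the left-hand map is an equivalence.
\end{proof}

\subsection{The Goodwillie layers of an odd sphere}

Let $h\ge2$. The Goodwillie tower of the identity \cite{Go} converges on $S^{2h-1}$, and its $l^{\text{th}}$ layer is the infinite loop space of $(\partial_l\wedge(S^{2h-1})^{\wedge l})_{h\Sigma_l}$. We quote the following from \cite[Theorems 3.13, 3.16 and 3.17]{AM}.

\begin{theorem}[Arone--Mahowald]\label{AM}
The $l^{\text{th}}$ layer is contractible unless $l$ is a power of $p$. The spectrum $L_k(h)$ of the $(p^k)^{\text{th}}$ layer has finite type. Its mod $p$ homology has a basis indexed by the sequences $(\epsilon_1,s_1,\dots,\epsilon_k,s_k)$ with
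\[ \epsilon_i\in\{0,1\},\qquad s_k\ge h,\qquad s_i>ps_{i+1}-\epsilon_{i+1}, \]
in degree $2h-1+\sum_i(2(p-1)s_i-\epsilon_i-1)$. For $k\ge1$ its cohomology is free over the subalgebra $\mathcal A(k-1)$ of the Steenrod algebra generated by $\beta$ and the $\mathcal P^{p^i}$ with $i\le k-2$.
\end{theorem}

Put $c_k(h)=2hp^k-2k-1$. These integers are odd and increase strictly with $k$.

\begin{lemma}\label{gap}
The spectrum $L_k(h)$ is $(c_k(h)-1)$-connected. For $k\ge1$ it is rationally trivial, $\pi_{c_k(h)}L_k(h)=\Z/p$, and $\pi_iL_k(h)=0$ for $c_k(h)<i\le c_k(h)+2k$.
\end{lemma}

\begin{proof}
Write $c=c_k(h)$. Substituting $s_k=h+t_k$ and $s_i=ps_{i+1}+(1-\epsilon_{i+1})+t_i$, with all $t_i\ge0$, shows that the Poincar\'e series of $L_k(h)$ is
\[ t^{c}\prod_{i=1}^k\frac{1+t^{2p^{i-1}-1}}{1-t^{2p^i-2}} . \]
This gives the connectivity. Let $k\ge1$. Freeness over $\beta$ gives rational triviality. In degrees below $\delta=2p^{k-1}(p-1)$, the product above agrees with the Poincar\'e series of the Steenrod algebra, and $\mathcal A(k-1)$ is the whole Steenrod algebra. The bottom class therefore defines a map $L_k(h)\to\Sigma^cH\Z/p$ that is injective, and hence bijective, on cohomology in degrees below $c+\delta$. This map is an isomorphism on $\pi_i$ for $i\le c+\delta-2$, and $\delta-2\ge2k$.
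\end{proof}

Apply the Goodwillie tower objectwise to $S^{2h-1,a}$. The layers are $\Omega^\infty\bL_k$, where $\bL_k(U)=L_k(h+a|U|)$. By Lemma \ref{stiefel},
\begin{equation}\label{layer}
\bL_k^{(w)}\simeq\bigl(\partial_{p^k}\wedge (S^{2h-1})^{\wedge p^k}\wedge\J(\C^w,\C^{ap^k})_+\bigr)_{h\Sigma_{p^k}} .
\end{equation}
This is contractible if $w>ap^k$. Otherwise it is $(c_k(h)-1)$-connected, by Lemma \ref{conn}. So $(S^{2h-1,a})^{(w)}$ is the limit of a tower with fibres $\Omega^\infty\bL_k^{(w)}$, whose connectivities tend to infinity uniformly in $a$ and $w$. In particular:
\begin{equation}\label{sphereconn}
\text{if $w>ap^{k-1}$, then $(S^{2h-1,a})^{(w)}$ is $(2hp^k-2k-2)$-connected.}
\end{equation}

\subsection{Passing to a colimit}

We say that a map, homotopy or fibration exists \emph{eventually} if it exists after precomposing all functors with $\psi^j$ for some $j$. It exists \emph{at infinity} if it exists after precomposing with $\psi^j\sigma$ for some $j$. In either case $j$ can be increased, by precomposing with $\psi$ or $\chi$ respectively, so finitely many such constructions can be combined. Set
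\[ [A,Y]^\ev=\colim_j\,[A\psi^j,Y\psi^j],\qquad [A,Y]^\infty=\colim_j\,[A\psi^j\sigma,Y\psi^j\sigma]. \]
Precomposition with $\sigma$ gives a map $[A,Y]^\ev\to[A,Y]^\infty$. Since $\psi0=0$, there is also an evaluation map $[A,Y]^\ev\to[A(0),Y(0)]$.

From now on fix $n\ge1$ and put
\[ m=np,\qquad \bS=S^{2m-1,p},\qquad c_k=c_k(m)=2np^{k+1}-2k-1 . \]

\begin{proposition}\label{groups}
Let $w>p$ and $2\le d<2nw$.
\begin{enumerate}
\item The group $[S^{d,w},\bS]^\ev$ has order at most $p$, and is zero if $d$ is even.
\item The group $[S^{d,w},\bS]^\infty$ has order at most $p$, and is zero unless $(d,w)=(c_k,p^{k+1})$ for some $k\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bL_k$ be the layers of $\bS$ and write $r=p^j$. Only finitely many layers affect $\pi_d$, independently of $j$, so it suffices to examine the colimit for each layer.

(a) By \eqref{layer}, $(\bL_k\psi^j)^{(rw)}$ is contractible unless $p^{k+1}\ge w$. Assume this inequality, so that $k\ge1$. The Stiefel manifold in \eqref{layer} is $\J(\C^{rw},\C^{rp^{k+1}})$, and the transition maps are $g\mapsto g\otimes1_{\C^p}$. If $p^{k+1}>w$, the connectivity of this manifold tends to infinity with $j$. If $p^{k+1}=w$, the transition maps are the block diagonal inclusions $\mathrm U(rw)\to\mathrm U(prw)$. These send each primitive generator of cohomology to a multiple of $p$, so they vanish on reduced mod $p$ homology. In both cases the colimit of the Stiefel manifolds is mod $p$ acyclic. Therefore the evaluation map
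\[ \colim_j\,(\bL_k\psi^j)^{(rw)}\longrightarrow L_k(m) \]
is a mod $p$ homology isomorphism. Both sides are rationally trivial, so it is an equivalence. Now $d<2nw\le2np^{k+1}$ gives $d\le c_k+2k$. By Lemma \ref{gap}, this layer contributes $\Z/p$ if $d=c_k$ and nothing otherwise. The $c_k$ are odd and distinct, which proves (a).

(b) Here the layers contribute $\pi_d\Omega^{2rw}(\bL_k\psi^j\sigma)^{(rw)}$. If $p^{k+1}\le w$, then $(\bL_k\psi^j)^{(rw+1)}$ is contractible, so by \eqref{deriv} the contribution is the same as in (a). If $p^{k+1}>w$, Lemma \ref{conn} shows that $\Omega^{2rw}(\bL_k\psi^j\sigma)^{(rw)}$ is $(c_k-1+2r(p^{k+1}-w))$-connected, so there is no contribution in the colimit.
\end{proof}

\subsection{Even complexes}

An \emph{even complex} is a functor $K=\colim K_w$ such that $K_0=*$ and $K_w$ is obtained from $K_{w-1}$ by attaching finitely many cones on $S^{2nw-1,w}$. We call these cones the cells of \emph{weight} $w$. The fibre of $K_w\to K$ is $(2(w+1)(n+|U|)-2)$-connected at $U$. So by Lemma \ref{conn}, every map of even complexes can be deformed to one that preserves the filtration, and the resulting maps $K_w\to K'_w$ are unique up to homotopy. We make such deformations without comment.

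Let $J$ denote the James construction, and put
\[ X=S^{2n,1},\qquad B=JX\simeq\Omega S^{2n+1,1},\qquad Z=J(X^{\wedge p})\simeq\Omega S^{2m+1,p}. \]
For $X=\Sigma X'$, the product $X^w$ is obtained naturally from the fat wedge by attaching a cone on the $w$-fold join of $X'$, which is $S^{2nw-1,w}$. So $B$ is an even complex with one cell of each positive weight. Likewise $Z$ is an even complex with one cell of each positive weight divisible by $p$, and $Z_p=S^{2m,p}$. A smash product of even complexes is an even complex.

\subsection{Descent from infinity}

Let $C=\bigcup_vC_v$ be the little $2$-cubes model of $\Omega^2\Sigma^2S^{2n-1,1}$, filtered by the number of cubes \cite{May}. We do not localize $C$. There is a natural $p$-localization $C\to\Omega B$, under which loop multiplication corresponds to maps $C_v\times C_{v'}\to C_{v+v'}$.

The permutation bundle with fibre $\C^u$ over the space of unordered $u$-tuples of distinct points of $\C$ is trivialized by the Vandermonde matrix, as in \cite{CMM}. Hence $C_u/C_{u-1}\cong D_u\wedge S^{0,u}$, where $D_u=C_u(0)/C_{u-1}(0)$. By \cite{CLM},
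\begin{equation}\label{homology}
H_*(\Omega^2S^{2n+1};\Z/p)\cong\bigotimes_{i\ge0}\Lambda(a_{2np^i-1})\otimes\bigotimes_{i\ge1}\Z/p[b_{2np^i-2}],
\end{equation}
and $\widetilde H_*(D_u;\Z/p)$ is spanned by the monomials of weight $u$, where the generators indexed by $i$ have weight $p^i$.

Let $A$ be a finite product of functors $C_v$. Then $A$ has a finite filtration with quotients $Q_u\wedge S^{0,u}$, $u\ge1$, where $Q_u$ is a finite wedge of smash products $D_{u_1}\wedge\dots\wedge D_{u_l}$ with $\sum u_i=u$. A monomial of weight $u$ has at least $\alpha(u)$ factors, where $\alpha(u)$ is the sum of the base $p$ digits of $u$. So the mod $p$ homology of $Q_u$ vanishes above degree $2nu-\alpha(u)$. Choose $k$ with $p^k\le u<p^{k+1}$ and write $u=p^{k+1}-t$. Then $\alpha(u)=(k+1)(p-1)-\alpha(t-1)\ge2k+3-t$, and so
\begin{equation}\label{digits}
2nu-\alpha(u)\le2np^{k+1}-2t-(2k+3-t)\le2np^{k+1}-2k-4 .
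\end{equation}

\begin{proposition}\label{descent}
Let $A$ be a finite product of functors $C_v$, and let $w$ be sufficiently large in terms of $A$. Let $\bS\to T\to Z_w$ be a fibre sequence that exists eventually. Then the maps
\[ [A,\Omega T]^\ev\to[A,\Omega T]^\infty,\quad [A,\Omega Z]^\ev\to[A,\Omega Z]^\infty,\quad [A,\Omega B_w]\to[A,\Omega B] \]
are bijections.
\end{proposition}

\begin{proof}
The last assertion follows from Lemma \ref{conn}, applied to the fibre of $B_w\to B$ and the finitely many filtration quotients of $A$.

For the other two, \eqref{shift} shows that it is enough to prove that the space $\Nat(S^{0,1}\wedge A\psi^j,Y\psi^j)$ is simply connected for $Y=T$ and $Y=Z$. Let $\Theta$ be the fibre of $Z_w\to Z$. By the two fibre sequences involving $Z_w$, it suffices to treat $Y=\bS$, $Z$ and $\Theta$. By the filtration of $A$, it suffices to show that each space
\[ \Map_*\bigl(Q_u,(Y\psi^j)^{(ru+1)}\bigr),\qquad r=p^j, \]
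is simply connected.

Let $p^k\le u<p^{k+1}$. Since $ru+1>rp\cdot p^{k-1}$, the estimate \eqref{sphereconn} shows that $(Y\psi^j)^{(ru+1)}$ is $(2np^{k+1}-2k-2)$-connected for $Y=\bS$ and for $Y=Z$. These spaces are $p$-local, so \eqref{digits} gives the claim. For $Y=\Theta$ and $u\le w$, Lemma \ref{conn} shows that $(Y\psi^j)^{(ru+1)}$ is $(2n(w+1)-2)$-connected, which is enough when $w$ is large.
\end{proof}

\section{Spherical fibrations and Anick's space}\label{s:fib}

\subsection{The obstruction groups}

Functors from $\J$ to unpointed spaces form an $\infty$-topos. Let $\Aut(\bS)$ be the group of equivalences in the internal mapping object $\underline{\Map}(\bS,\bS)$. For an objectwise connected pointed functor $K$, the set
\[ \Fib(K)=[K,B\!\Aut(\bS)] \]
classifies fibre sequences $\bS\to Y\to K$ (see \cite[\S6.1.6]{Lu}). Precomposition preserves fibre sequences. So we may define $\Fib^\ev(K)$ and $\Fib^\infty(K)$ as colimits, using the fibres $\bS\psi^j$ and $\bS\psi^j\sigma$. As usual, a fibration over $K$ extends over $K\cup_\theta CA$ if and only if its pullback along $\theta$ is trivial, and two extensions differ by the action of an element of $\Fib(\Sigma A)$.

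Evaluation at the base point gives a fibre sequence $\underline{\Map}_*(\bS,\bS)\to\underline{\Map}(\bS,\bS)\to\bS$, based at the identity. Since $\bS$ is a suspension, $\underline{\Map}_*(\bS,\bS)$ is a loop object, and translation moves its base point from the identity to the zero map. For $d\ge2$ we obtain an exact sequence
\begin{equation}\label{exact}
[S^{d+2m-2,w+p},\bS]\to\Fib(S^{d,w})\to[S^{d-1,w},\bS]\to[S^{d+2m-3,w+p},\bS].
\end{equation}
The construction commutes with precomposition, so the same sequence is exact eventually and at infinity.

For $(d,w)=(2m,p)$ the last group in \eqref{exact} vanishes by \eqref{sphereconn}, because $4m-3\le2mp-4$. We may therefore fix a fibration
\[ \tau\in\Fib(S^{2m,p}) \]
that maps to the identity of $\bS$.

\begin{lemma}\label{obs}
Let $w>p$.
\begin{enumerate}
\item $\Fib^\ev(S^{2nw-1,w})$ and $\Fib^\infty(S^{2nw-1,w})$ are annihilated by $p$.
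\item $\Fib^\infty(S^{2nw-1,w})=0$ unless $w=p(p-1)$.
\item $\Fib^\infty(S^{2nw,w})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{groups} to \eqref{exact}. For $d=2nw-1$, the third term vanishes because $d-1$ is even, and the first has order at most $p$. At infinity the first term vanishes unless $w+p=p^{k+1}$ and $2n(w+p)-3=c_k$, which forces $k=1$. For $d=2nw$, the first term vanishes by parity. The third vanishes at infinity because $2np^{k+1}-1\ne c_k$ for $k\ge1$.
\end{proof}

Let $y$ generate $H^{2m}(Z(0);\Z_{(p)})$.

\begin{proposition}\label{classify}
Let $K$ be an even complex with finitely many cells.
\begin{enumerate}
\item The restriction $\Fib^\infty(K)\to\Fib^\infty(K_p)$ is injective.
\item Let $e\colon K\to Z$ be a map such that $e(0)^*(y^{p-1})$ is divisible by $p$. Then the pullback of $\tau$ along $e\colon K_p\to Z_p$ extends over $K$ at infinity.
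\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows cell by cell from Lemma \ref{obs}(c).

For (b), put $u=p(p-1)$. By Lemma \ref{obs}(b), $\tau$ extends at infinity over $Z_{u-1}$. Pull this extension back to $K_{u-1}$. Let $\theta$ be the attaching map of a cell of $K$ of weight $u$, and let $\Theta$ be the fibre of $Z_{u-1}\to Z$. The restriction of $e$ to the cell gives a lift of $e\theta$ to $\Theta$. By Lemma \ref{conn} and the relative Hurewicz theorem,
\[ [S^{2nu-1,u},\Theta]\cong\pi_{2nu-1}\Theta(0)\cong H_{2nu}(Z(0))\cong\Z_{(p)}, \]
and the lift corresponds to the image of the homology class of the cell. The class $y^{p-1}$ generates $H^{2nu}(Z(0))$, so this image is divisible by $p$. Hence $e\theta$ is divisible by $p$, and the obstruction on this cell vanishes by Lemma \ref{obs}(a). The obstructions in higher weights vanish by Lemma \ref{obs}(b).
\end{proof}

\subsection{Recognizing Anick's space}

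In this subsection we work with ordinary spaces. Let $P^{2m+1}(p)=S^{2m}\cup_pe^{2m+1}$. Following \cite{CMN1,CMN2}, let $F^{2m+1}$ and $E^{2m+1}$ be the fibres of the maps from $P^{2m+1}(p)$ to $S^{2m+1}$ and to $S^{2m+1}\{p\}$. There is a fibration sequence
\[ \Omega^2S^{2m+1}\longrightarrow E^{2m+1}\longrightarrow F^{2m+1}\xrightarrow{\ \varepsilon\ }\Omega S^{2m+1}, \]
in which $\varepsilon$ is an isomorphism on $H_{2m}$. The space $F^{2m+1}$ has one cell in each dimension $2mk$. The pullback of $E^{2m+1}$ along the connecting map $\partial\colon\Omega S^{2m+1}\to F^{2m+1}$ is $\Omega S^{2m+1}\{p\}$. Let $E_{(k)}$ be the part of $E^{2m+1}$ over the $2mk$-skeleton. We need the following known results, which hold for any $m\ge1$.

\begin{theorem}[Gray, Theriault]\label{known}
\leavevmode
\begin{enumerate}
\item The fibre of the suspension $S^{2m}\to\Omega S^{2m+1}$ is $BW_m\times S^{4m-1}$, and the connecting map is $\nu$ followed by the inclusion of the first factor. The map $\Sigma^2\nu$ has a right homotopy inverse \cite{G88}.
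\item $BW_m$ is an $H$-space with null homotopic $p^{\text{th}}$ power map, and $\nu$ is an $H$-map \cite{G88,T08}.
\item For $k\ge2$, every map $E_{(k-1)}\to BW_m$ extends over $E_{(k)}$ \cite[\S3]{GT}.
\item For any extension $\nu^E\colon E^{2m+1}\to BW_m$ of $\nu$, the fibre of the composite $\Omega S^{2m+1}\{p\}\to E^{2m+1}\to BW_m$ is Anick's space $T^{2m+1}(p)$. It is an $H$-space, its projection to $\Omega S^{2m+1}$ gives the fibration \eqref{anick}, and its homotopy type does not depend on the choices \cite[\S\S3--4]{GT}; see also \cite[\S1.3]{G17}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{recognize}
Let $S^{2m-1}\to R\to F^{2m+1}$ be a fibration such that the composite $R\to F^{2m+1}\xrightarrow{\varepsilon}\Omega S^{2m+1}$ is null homotopic. Then its pullback along $\partial$ is an Anick fibration with total space $T^{2m+1}(p)$.
\end{lemma}

\begin{proof}
Write $G=\Omega^2S^{2m+1}$. A null homotopy gives a map $R\to E^{2m+1}$ over $F^{2m+1}$. The map $\Omega\varepsilon$ factors, up to sign, through the induced map of fibres $S^{2m-1}\to G$. So the latter has degree prime to $p$, and we may take it to be $E^2$. Let $\bar\nu\colon G\cup CS^{2m-1}\to BW_m$ be given by $\nu$ and the null homotopy that exhibits $S^{2m-1}$ as its fibre.

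We extend $\bar\nu$ to $E^{2m+1}\cup CR$ by induction over the cells of $F^{2m+1}$. Such an extension is a section of a fibration over $F^{2m+1}$ with fibre $\Map_*(G\cup CS^{2m-1},BW_m)$. The obstruction on the $2mk$-cell lies in $\pi_{2mk-1}$ of this fibre. Consider the fibre sequence
\[ \Map_*(G\cup CS^{2m-1},BW_m)\longrightarrow\Map(G,BW_m)\longrightarrow\Map(S^{2m-1},BW_m), \]
based at $\bar\nu$. The image of the obstruction in the middle term is the obstruction to extending the underlying map $E_{(k-1)}\to BW_m$ over $E_{(k)}$. It vanishes by Theorem \ref{known}(a) if $k=1$ and by Theorem \ref{known}(c) if $k\ge2$.

Since $BW_m$ is a connected $H$-space, we may compute the homotopy groups of the last two terms at the constant map. Evaluation gives a left homotopy inverse of $\Sigma^2E^2$, so the second map is onto on $\pi_i$ for $i\ge2$. The first map is therefore injective on $\pi_{2mk-1}$, and the obstruction vanishes.

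We obtain an extension $\nu^E$ of $\nu$ together with a map from $R$ to the fibre of $\nu^E$. This is a map over $F^{2m+1}$ and an equivalence on fibres, hence an equivalence. Now pull back along $\partial$ and apply Theorem \ref{known}(d).
\end{proof}

\subsection{A natural Anick fibration}

Let $F$ be the fibre of the pinch map $P^{2m+1}(p)\wedge S^{0,p}\to S^{2m+1,p}$. Then $F(U)=F^{2h+1}$, where $h=m+p|U|$. The maps $\partial\colon Z\to F$ and $\varepsilon\colon F\to Z$ and the holonomy action $Z\times F\to F$ are natural in $U$. By \cite{CMN1}, $\widetilde H_*(F(U))$ is a free module over the polynomial algebra $H_*(Z(U))$ on one generator of degree $2h$. The bottom cell gives a map $S^{2m,p}\to F$, and we orient it so that $\partial$ has degree $p$ there. The next lemma is a natural version of a result in \cite[\S3]{GT}.

\begin{lemma}\label{divisible}
The functor $F$ is an even complex with one cell of each weight $pk$, $k\ge1$. For $k\ge2$ the attaching map of this cell is divisible by $p$.
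\end{lemma}

\begin{proof}
Let $M_k=P^{2mk}(p)\wedge S^{0,pk}$. We first construct maps $\mu_k\colon M_k\to F$ that are objectwise onto on $H_{2hk}(-;\Z/p)$. Let $\mu_1$ be the pinch map $M_1\to S^{2m,p}$ followed by the inclusion of the bottom cell of $F$. Let $z\colon M_1\to Z$ be defined in the same way. Then $\partial z$ is null homotopic. Hence the composite
\[ M_1\times M_{k-1}\xrightarrow{z\times\mu_{k-1}}Z\times F\longrightarrow F \]
factors through $(M_1)_+\wedge M_{k-1}\simeq M_{k-1}\vee(M_1\wedge M_{k-1})$. Since $p$ is odd, $M_k$ is a wedge summand of $M_1\wedge M_{k-1}$ carrying the top homology class. Let $\mu_k$ be the restriction to this summand. It has the required property by the module structure of $\widetilde H_*(F(U))$.

Put $F_p=S^{2m,p}$, and suppose that $F_{p(k-1)}\to F$ has been constructed and is objectwise the inclusion of the $2h(k-1)$-skeleton. By Lemma \ref{conn}, the restriction of $\mu_k$ to $S^{2mk-1,pk}$ lifts to a map $\theta$ into $F_{p(k-1)}$. Let $F_{pk}$ be the pushout of $\theta$ and the inclusion $S^{2mk-1,pk}\to M_k$. This is the mapping cone of $p\theta$. The induced map $F_{pk}\to F$ is objectwise an isomorphism on $H_{2hk}$, which completes the induction.
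\end{proof}

\begin{proposition}\label{natanick}
There is an Anick fibration $T^{2m+1}(p)\to\Omega S^{2m+1}$ with the following property. For each $w\ge p$ there is eventually a fibre sequence
\[ \xi_w\colon\quad\bS\longrightarrow T_w\longrightarrow Z_w \]
whose value at $U=0$ is the restriction of this Anick fibration to $Z_w(0)$, and whose restriction to $Z_p$ is the pullback of $\tau$ along the degree $p$ map.
\end{proposition}

\begin{proof}
By Lemmas \ref{divisible} and \ref{obs}(a), the fibration $\tau$ over $F_p$ extends eventually over each $F_{pk}$ in turn. Let $R_k$ be the total space over $F_{pk}$. Evaluating at $0$ and taking the union gives a fibration $S^{2m-1}\to R\to F^{2m+1}$.

We check the hypothesis of Lemma \ref{recognize}, suppressing precomposition with $\psi^j$ from the notation. The functor $R_1$ is the pushout of the projection and the clutching map $\bS\times\bS\to\bS$. The clutching map is homotopic to the identity on each axis, so after a shear this pushout is the join $\bS*\bS=S^{4m-1,2p}$. For $k\ge2$,
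\[ R_k/R_{k-1}\simeq S^{2mk,pk}\wedge\bS_+\simeq S^{2mk,pk}\vee S^{2m(k+1)-1,p(k+1)} . \]
Now $[S^{d,pk}\psi^j,Z\psi^j]=0$ whenever $k\ge2$ and $d\le2mk$. Indeed, if $p^{i-1}<k\le p^i$, then \eqref{sphereconn} shows that $(Z\psi^j)^{(p^{j+1}k)}$ is $(2(m+1)p^i-2i-3)$-connected, and this number exceeds $2mk$. So the composite $R_1\to F\xrightarrow{\varepsilon}Z$ is null homotopic, and any null homotopy on $R_{k-1}$ extends over $R_k$. At $U=0$ these give a null homotopy of $R\to\Omega S^{2m+1}$.

By Lemma \ref{recognize}, $\partial^*R$ is an Anick fibration. Define $\xi_w$ by pulling back along $\partial\colon Z_w\to F_w$.
\end{proof}

\section{The Proof of Theorem \ref{main}}

Write $T=T^{2m+1}(p)$ for the space of Proposition \ref{natanick}. We first lift $\Omega H$ at infinity, keeping track of the $H$-deviation of the lift. We then descend to $U=0$ and correct the lift to an $H$-map. Finally we factor this $H$-map through $\nu$.

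For a map $s$ between loop objects, and homotopy classes $a,b$ of maps into its source, put $D_s(a,b)=s(ab)s(b)^{-1}s(a)^{-1}$. We shall consider the identity
\begin{equation}\label{quadratic}
D_s(aa',b)=D_s(a,b)\,D_s(a',b).
\end{equation}

Let $H_i\colon B\to J(X^{\wedge i})$ be the James--Hopf invariants, which are natural in $U$, and let $H=H_p\colon B\to Z$.

\begin{lemma}\label{liftinfty}
For each $w\ge p$ there is at infinity a lift $s\colon\Omega B_w\to\Omega T_w$ of $\Omega H\colon\Omega B_w\to\Omega Z_w$ that satisfies \eqref{quadratic}.
\end{lemma}

\begin{proof}
Let $\widetilde H_i\colon\Sigma B\to\Sigma X^{\wedge i}$ be adjoint to $H_i$. Let $e\colon B\wedge B\to Z$ be adjoint to the composite
\[ \Sigma B\wedge B\xrightarrow{\widetilde H_1\wedge1}\Sigma X\wedge B\cong X\wedge\Sigma B\xrightarrow{1\wedge\widetilde H_{p-1}}X\wedge\Sigma X^{\wedge(p-1)}\cong\Sigma X^{\wedge p}. \]
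At $U=0$, let $\gamma_i$ be the divided power basis of $H^*(\Omega S^{2n+1})$. Then $H^*y=\gamma_p$ and $e^*y=\gamma_1\otimes\gamma_{p-1}$. Since $\gamma_{p-1}^2=\binom{2p-2}{p-1}\gamma_{2p-2}$ is divisible by $p$, so is $e^*(y^{p-1})$. By Proposition \ref{classify}(b), there is at infinity a fibration $\eta$ over $B_w\wedge B_w$ that restricts to $e^*\tau$ in weights at most $p$.

Let $\Delta\colon B_w\to B_w\wedge B_w$ be the reduced diagonal. Over $B_p$, the fibrations $\Delta^*\eta$ and $H^*\xi_w$ are the pullbacks of $\tau$ along $e\Delta$ and $p\circ H$. By Lemma \ref{conn}, a natural map $B_p\to S^{2m,p}$ factors through the top cell and is determined by its degree at $U=0$. Both maps have degree $p$, because $\gamma_1\gamma_{p-1}=p\gamma_p$. Proposition \ref{classify}(a) now gives
\begin{equation}\label{key}
\Delta^*\eta=H^*\xi_w\quad\text{in }\Fib^\infty(B_w).
\end{equation}

For the rest of the proof we work at a stage where \eqref{key} holds. Let $Y\to B_w\times B_w$ be the pullback of $\eta$, and let $Y_\Delta$ be its restriction to the diagonal. By \eqref{key} there is a map $Y_\Delta\to T_w$ covering $H$. Over each axis $Y$ is the product $\bS\times B_w$. So for any functor $A$ we get natural homomorphisms
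\[ s_1,s_2\colon[A,\Omega B_w]\longrightarrow[A,\Omega Y], \]
which cover the inclusions of the two factors and whose images commute with the image $N$ of $[A,\Omega\bS]$. The commutator
\[ \kappa(b,a)=s_1(b)s_2(a)s_1(b)^{-1}s_2(a)^{-1} \]
projects trivially to the base, so it lies in $N$. It therefore commutes with the images of $s_1$ and $s_2$. It follows that $\kappa(b,aa')=\kappa(b,a)\kappa(b,a')$, and that $s(a)=s_1(a)s_2(a)$ satisfies $s(ab)=\kappa(b,a)s(a)s(b)$. Thus $s$ satisfies \eqref{quadratic}.

The sections over the axes show that $[A,\Omega^2Y]\to[A,\Omega^2(B_w\times B_w)]$ is onto. By the Mayer--Vietoris sequence of the pullback, $[A,\Omega Y_\Delta]$ is therefore the subgroup of $[A,\Omega Y]$ lying over the diagonal. So $s$ takes values in $[A,\Omega Y_\Delta]$. Composing with the map to $[A,\Omega T_w]$ and applying the Yoneda lemma gives the lift.
\end{proof}

\begin{proposition}\label{Hlift}
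The map $\Omega H\colon\Omega^2S^{2n+1}\to\Omega^2S^{2m+1}$ lifts to an $H$-map $\ell\colon\Omega^2S^{2n+1}\to\Omega T$.
\end{proposition}

\begin{proof}
Fix $v$, and take $w$ so large that Proposition \ref{descent} applies to both $C_{3v}$ and $(C_v)^3$. Lift $C_{3v}\to\Omega B$ to $\Omega B_w$ and compose with the map $s$ of Lemma \ref{liftinfty}. By Proposition \ref{descent}, the resulting class in $[C_{3v},\Omega T_w]^\infty$ comes from a class $s_v\in[C_{3v},\Omega T_w]^\ev$.

Let $a,a',b$ be the three projections $(C_v)^3\to C_v$. All the products of $a,a',b$ that occur in \eqref{quadratic} are maps $(C_v)^3\to C_{3v}$. So \eqref{quadratic} makes sense for $s_v$, as an equation in $[(C_v)^3,\Omega T_w]^\ev$. It holds at infinity by Lemma \ref{liftinfty} and the third bijection of Proposition \ref{descent}. It therefore holds eventually, by the first bijection. By the second bijection, $s_v$ eventually lifts $\Omega H$.

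Now evaluate at $U=0$. We find that the set $\mathcal L_v\subset[C_{3v}(0),\Omega T]$ of lifts of $\Omega H$ satisfying \eqref{quadratic} on $C_v(0)^3$ is nonempty. It is finite, because $\Omega T$ has finite homotopy groups. Hence the inverse limit of the $\mathcal L_v$ is nonempty, and an element of it gives a map $\ell_0\colon\Omega^2S^{2n+1}\to\Omega T$. The groups $[\Sigma (C_v(0)^3),\Omega T]$ are finite. So are the groups $[\Sigma C_v(0),\Omega^2S^{2m+1}]$, since the reduced rational homology of $C_v(0)$ lies in degree $2n-1$. The relevant $\lim^1$ terms therefore vanish, and $\ell_0$ lifts $\Omega H$ and satisfies \eqref{quadratic}.

Since $T$ is an $H$-space, the groups $[-,\Omega T]$ are abelian. They are $\Z_{(p)}$-modules, and we write them additively. As $\Omega^2S^{2n+1}$ is homotopy commutative, $D=D_{\ell_0}$ is symmetric. By \eqref{quadratic} it is then biadditive. Hence
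\[ \ell(a)=\ell_0(a)-\tfrac12D(a,a) \]
is additive and defines an $H$-map. Since $\Omega H$ is an $H$-map, $D$ projects trivially to $\Omega^2S^{2m+1}$. So $\ell$ still lifts $\Omega H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The fibre of $S^{2n}\to\Omega S^{2n+1}$ is a principal fibration over a suspension. It is therefore the homotopy pushout of the projection and the action
\[ \Omega^2S^{2n+1}\longleftarrow S^{2n-1}\times\Omega^2S^{2n+1}\longrightarrow\Omega^2S^{2n+1}, \]
where $S^{2n-1}$ acts through $E^2$. The composite $\ell\circ E^2$ is null homotopic because $\Omega T$ is $(2m-3)$-connected. Since $\ell$ is an $H$-map, it extends over this pushout. By Theorem \ref{known}(a), we obtain a map $f\colon BW_n\to\Omega T$ with $f\nu\simeq\ell$.

To see that $f$ is an equivalence, note that $\ell$ gives a map between the fibrations
\begin{gather*}
\Omega J_{p-1}(S^{2n})\longrightarrow\Omega^2S^{2n+1}\xrightarrow{\Omega H}\Omega^2S^{2m+1},\\
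\Omega S^{2m-1}\longrightarrow\Omega T\longrightarrow\Omega^2S^{2m+1},
\end{gather*}
the first of which is the loop of the James--Toda fibration \cite{To}. Let $g$ be the map of fibres. Over $\Z_{(p)}$, the cohomology of $\Omega S^{2m-1}$ is a divided power algebra on a class of degree $2m-2$. That of $\Omega J_{p-1}(S^{2n})$ is the tensor product of such an algebra with an exterior algebra on a class of degree $2n-1$. Both total spaces have $H_{2m-2}=\Z/p$. So in both fibrations the generator of $H_{2m-1}(\Omega^2S^{2m+1})$ transgresses to $p$ times a generator, and $g$ is an isomorphism on $H_{2m-2}$. By the divided power structure $g^*$ is split injective, so $g$ is onto in mod $p$ homology.

The mod $p$ homology Serre spectral sequence of the first fibration collapses, by \eqref{homology} and a count of dimensions. It maps onto that of the second at $E^2$. So the second collapses as well, and $\ell_*$ is onto. Hence $f_*$ is onto. Moreover $\Omega T$ has the Poincar\'e series of $\Omega S^{2m-1}\times\Omega^2S^{2m+1}$. This is the Poincar\'e series of $BW_n$, whose homology is the quotient of \eqref{homology} by $a_{2n-1}$ \cite{G88}. So $f$ is a mod $p$ homology isomorphism of simply connected spaces of finite type, and hence an equivalence.

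Finally, $\nu$ and $f\nu$ are $H$-maps. So the two maps $BW_n\times BW_n\to\Omega T$ obtained by multiplying before or after applying $f$ agree after precomposition with $\nu\times\nu$. Since $\Sigma^2\nu$ has a right homotopy inverse, so does $\Sigma^2(\nu\times\nu)$. Since $T$ is an $H$-space, $\Omega T$ is a retract of $\Omega^2\Sigma T$. Precomposition with $\nu\times\nu$ is therefore injective on homotopy classes of maps into $\Omega T$, and $f$ is an $H$-map.
\end{proof}

\section{Applications}

Corollary \ref{double} follows from Theorem \ref{main} by looping. We record three further consequences.

\subsection{The secondary $EHP$ sequences}

Gray and Theriault \cite{GT} constructed two families of $EHP$ fibrations for the mod $p^r$ Moore spectrum, with base spaces $BW_n$. By Theorem \ref{main}, every term in them is now an Anick space, the fibre of a degree map, or the loop space of one of these.

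\begin{corollary}
For all $n,r\ge1$ there are homotopy fibrations
\begin{gather*}
T^{2n+1}(p^r)\longrightarrow\Omega S^{2n+1}\{p^r\}\longrightarrow\Omega T^{2np+1}(p),\\
S^{2n+1}\{p^r\}\longrightarrow\Omega T^{2n+3}(p^r)\longrightarrow\Omega T^{2(n+1)p+1}(p).
\end{gather*}
\end{corollary}

\subsection{The loop space $\Omega S^{2n+1}\{p\}$}

For $n>1$, Amelotte's decomposition of $\Omega S^{2n+1}\{p\}$ as $T^{2n+1}(p)\times\Omega T^{2np+1}(p)$ requires an element of Kervaire invariant one. He also showed that $\Sigma^2\Omega S^{2n+1}\{p\}\simeq\Sigma^2(T^{2n+1}(p)\times BW_n)$ for all $n$ \cite[Proposition 4.1]{Am}. So the decomposition always holds after two suspensions.

\begin{corollary}
For all $n\ge1$,
\[ \Sigma^2\Omega S^{2n+1}\{p\}\simeq\Sigma^2\bigl(T^{2n+1}(p)\times\Omega T^{2np+1}(p)\bigr). \]
\end{corollary}

\subsection{Exponents of mod $3$ Anick spaces}

Anick and Gray conjectured that $T^{2n+1}(p)$ has homotopy exponent $p$. This is known for $p\ge5$. At $p=3$, the general upper bound recorded in \cite[\S3.2]{Am} is $9$, and the bound $3$ is obtained there for $T^7(3)$, $T^{19}(3)$, $T^{55}(3)$ and $T^{163}(3)$. Theorems \ref{main} and \ref{known}(b) give it for an infinite family.

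\begin{corollary}
For every $n\ge1$, the third power map on $\Omega T^{6n+1}(3)$ is null homotopic. In particular, $3\cdot\pi_*(T^{6n+1}(3))=0$.
\end{corollary}

\end{document}
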